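\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mob}{\operatorname{mob}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
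\newtheorem{example}[theorem]{\bf Example}
\numberwithin{equation}{section}

\begin{document}

\title[The $p$-adic distribution of special loci on curves]{The $p$-adic distribution of isogeny loci\\ and Noether--Lefschetz loci on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $p$-adic limit distribution of the isogeny loci on a curve in a product of two modular curves, and of the Noether--Lefschetz loci on a curve with good reduction in an orthogonal Shimura variety. The limit is the canonical measure plus an explicit correction coming from the supersingular points; in particular we confirm an expectation of Townsend.
\end{abstract}

\maketitle

\section{Introduction}

Noether--Lefschetz loci are the sets of points, in the base $Y$ of a family of K3 surfaces, at which the Picard number jumps. Isogeny loci are their analogue for families of pairs of elliptic curves. In both situations $Y$ maps to a Shimura variety $S$ of orthogonal type, and the loci are cut out by the {\it special divisors} $Z(m)$ of $S$. When $Y$ is a curve each locus is finite, and one can ask for the limit, as $m\to\infty$, of the measures
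\begin{equation}
\label{measures}
\frac{1}{a(m)}\,[Z(m)|_Y],
\end{equation}
where $a(m)$ is an Eisenstein coefficient that measures the size of $Z(m)$. Over $\bC$ the limit is the curvature form of the Hodge bundle, by a theorem of Tayou \cite{Ta}. Over $\bC_p$ the union of the loci is nowhere dense in the presence of good reduction \cite{MaPo}, and the natural place to look for a limit is the Berkovich space $Y^{\an}$.

For Hecke orbits and CM points on the $j$-line the $p$-adic limits were found by Herrero, Menares and Rivera-Letelier \cite{HMR1,HMR2}. The closest result on \eqref{measures} is due to Townsend \cite[Thm.~1.1]{To}. He considers a smooth non-special curve in $X(1)\times X(1)$ with irreducible reduction, and shows that its intersections with the modular curves $Y_0(N)$ equidistribute to the canonical point in two cases: when $v_p(N)\to\infty$, and when the curve has no point at which both coordinates have supersingular reduction. He expects this to fail in all other cases and gives examples. The limits in those cases, and the limits for reducible reduction, are left open.

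In this paper we answer these questions for every non-special curve on which both coordinates vary, with no hypothesis on its reduction. We show that the measures converge whenever $N$ converges in $\bZ_p$, we give a formula for the limit, and we prove that Townsend's two conditions exhaust the cases in which the limit is the canonical measure. We also prove a $p$-adic analogue of Tayou's theorem for orthogonal Shimura varieties of dimension at least $3$, which covers families of K3 surfaces. In that setting we work on the locus of good reduction. All the asymptotics come with a power saving.

The idea of the proof is the following. By the Poincar\'e--Lelong formula, the measure \eqref{measures} is known once a local equation of $Z(m)$ has been evaluated at the points of $Y^{\an}$ of type II. The valuation of such an equation is a sum, over the special endomorphisms $s$ of the reduction with $s\circ s=m$, of the {\it depth} to which $s$ lifts. Sums of this kind were estimated over number fields and function fields in \cite{Ch,MST,SSTT}, and we take from \cite{MST,SSTT} the comparison of local lattice counts with Eisenstein coefficients. In those settings a single $s$ may lift very deep, and the estimates are upper bounds that hold for most $m$, or on average. Our main point is that this cannot happen at a point of type II. At such a point $s$ need not even lift modulo $p$. However $p^{\nu}s$ does, for $\nu$ logarithmic in the ramification, and after dividing by $p^{\nu}$ the crystalline obstruction becomes a linear map on the whole lattice of special endomorphisms. A monodromy argument shows that this map remains injective on the $p$-adic completion of the lattice. The depth is then a locally constant function of the non-zero $p$-adic vector $s$, and Siegel's formula evaluates the sum for every $m$.

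\section{Main concepts and statements}

\subsection{Basic fields and curves}\label{basic}
We fix a prime $p$ and normalize valuations by $v(p)=1$. The letter $\Omega$ denotes a complete algebraically closed real-valued extension of $\bC_p$. We write $\Omega^{\circ}$ for its valuation ring and set $I_r=\{a\in\Omega^{\circ};\ v(a)\geq r\}$ for $r>0$. The number $\epsilon>0$ is arbitrary. Implied constants may depend on everything except the integers $m$ and $N$.

Let $Y$ be a smooth connected curve over $\bC_p$ with smooth completion $\overline{Y}$. A {\it test function} is a function $\varphi$ on $\overline{Y}^{\an}$ that factors through the retraction onto a skeleton with vertices of type II and is affine on the edges. Its Laplacian $\Delta\varphi$ is the finite signed measure whose mass at a vertex is the sum of the outgoing slopes of $\varphi$; it has total mass $0$. For a divisor $D=\sum n_x x$ we set $[D](\varphi)=\sum n_x\varphi(x)$. We use three standard facts \cite{BPR,Th}.

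1) If $f$ is meromorphic on an open set containing the support of $\varphi$, and is not zero on any component of that set, then
\begin{equation}
\label{PL}
[\dv f](\varphi)=-\int v(f)\,\Delta\varphi .
\end{equation}

2) Let $X\subset\overline{Y}^{\an}$ be open. Every continuous function with compact support in $X$ is a uniform limit of test functions supported in a fixed compact subset of $X$. So a positive functional on the test functions supported in $X$ is a Radon measure on $X$, and vague convergence of such measures can be checked on test functions.

3) For any two points $\xi,\xi'$ of type II there is a test function with $\Delta\varphi=\delta_{\xi}-\delta_{\xi'}$.

\subsection{Special endomorphisms}\label{special}
We consider two cases. Each comes with a quadratic lattice $(L,Q)$ of signature $(n,2)$, a smooth scheme $\cS$ over $\bZ_{(p)}$ with generic fiber $S$, and an abelian scheme $A$ over $\cS$.

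In the {\it orthogonal case}, $n\geq 3$, $p$ is odd, and $L$ is self-dual at $p$. The scheme $\cS$ is the integral canonical model of the GSpin Shimura variety of $L$, for a neat level that is hyperspecial at $p$, preserves $L$, and acts trivially on $L^{\vee}/L$. The abelian scheme $A$ is the Kuga--Satake scheme.

In the {\it modular case}, $n=2$, $p$ is arbitrary, and $L=M_2(\bZ)$ with $Q=\det$. The scheme $\cS$ is $Y(M)\times Y(M)$ for some $M\geq 3$ prime to $p$, and $A=E_1\times E_2$. The special endomorphisms are the pairs formed by a homomorphism $E_1\to E_2$ and its dual.

The following properties are classical in the modular case \cite{GK}. For the orthogonal case see \cite[\S\S4--5]{MP}, \cite[\S4]{AGHM} and \cite[\S6]{HM}.

\smallskip

(S1) For a connected $\cS$-scheme $T$ there is a group $V(T)\subset\End(A_T)$ of {\it special endomorphisms}. It carries a positive definite integral quadratic form $Q$ with $s\circ s=Q(s)$. An endomorphism is special as soon as it is special at one geometric point.

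(S2) Let $y$ be a geometric point of characteristic $p$ and let $\ell\neq p$. Then $V(y)\otimes\bZ_{\ell}$ is isometric to a saturated submodule of $L_{\ell}:=L\otimes\bZ_{\ell}$.

(S3) Let $H=H^1_{\dR}(A/\cS)$. There is a horizontal subbundle $V_{\dR}\subset\End(H)$ of rank $n+2$ on which $s\mapsto s\circ s$ is a non-degenerate quadratic form. It contains the crystalline realizations of the special endomorphisms. It also contains the Hodge bundle $\omega$ as an isotropic line, and a section of $V_{\dR}$ preserves the Hodge filtration $\Fil\subset H$ if and only if it is orthogonal to $\omega$.

(S4) For $m\geq 1$ the special endomorphisms with $Q(s)=m$ are represented by a finite unramified $\cS$-scheme $Z(m)$. Over the strict henselization at a geometric point $y$, it is a disjoint union of Cartier divisors $f_s=0$, indexed by the $s\in V(y)$ with $Q(s)=m$. We view $Z(m)$ as an effective Cartier divisor on $\cS$.

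\smallskip

Fix an isomorphism $\bC_p\simeq\bC$. A curve $Y\to S_{\bC_p}$ is {\it Hodge generic} if the map is not constant and its image lies in no special subvariety of positive codimension. In the modular case we also require both coordinates to be non-constant.

A point $\xi\in Y^{\an}$ gives a point $x\in Y(\Omega)$ for any $\Omega$ containing its completed residue field ${\mathcal H}(\xi)$. We say that $\xi$ has {\it good reduction} if $x$ extends to a point of $\cS(\Omega^{\circ})$. Let $X\subset Y^{\an}$ be an open set of such points and let $\cL\in\Pic(\cS)$. For a test function $\varphi$ supported in $X$ we set
\begin{equation}
\label{c1}
c_1(\cL)(\varphi):=[\dv\tau](\varphi)+\int v(\tau)\,\Delta\varphi .
\end{equation}
Here $\tau$ is a non-zero rational section of $\cL|_Y$, and $v(\tau)$ is computed at $\xi$ by means of the lattice $x^*\cL$. By \eqref{PL} this does not depend on $\tau$. It is the Chambert-Loir measure of $\cL$ on $X$ \cite{CL}.

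\subsection{Depth and mean depth}
Let $x\in\cS(\Omega^{\circ})$ have reduction $y$. We set $\Lambda=V(y)$ and $\Lambda_p=\Lambda\otimes\bZ_p$.

\begin{definition}
The {\it depth} of $s\in\Lambda$ at $x$ is
$$g_x(s):=\sup\{r>0;\ s\text{ lifts to an endomorphism of }A_x\text{ modulo }I_r\}.$$
We call $x$ and $y$ {\it supersingular} if $\Lambda$ has rank $n+2$.
\end{definition}

In the modular case the last condition says that both reductions are supersingular. In the orthogonal case it agrees with the usual notion \cite{HP}, but we will not need this.

The pair $(\Lambda,g_x)$ does not change when $\Omega$ is enlarged, and any two fields $\Omega$ containing ${\mathcal H}(\xi)$ have a common enlargement over ${\mathcal H}(\xi)$. So a point $\xi\in Y^{\an}$ with good reduction determines a pair $(\Lambda,g_{\xi})$ up to isomorphism. Suppose that $Y$ is Hodge generic and $\xi$ is of type II. We will see in Section \ref{crys} that $g_{\xi}$ then extends to a locally constant function on $\Lambda_p\setminus\{0\}$, with at most logarithmic growth at $0$.

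For a non-degenerate quadratic $\bZ_{\ell}$-lattice $B$ of rank $n+2$ and for $m\in\bZ_{\ell}$, let $\lambda_m$ be the measure on $B$ defined by
$$\int u\,d\lambda_m=\lim_{t\to\infty}\ell^t\int_{Q(s)\equiv m\bmod \ell^t}u(s)\,ds,$$
where $ds$ is the Haar measure of total mass $1$. The total mass $\delta(B,m)$ of $\lambda_m$ is the usual local density. Put $P=B\setminus\ell B$. Since $Q$ is a submersion on $P$, the integral $\int_P u\,d\lambda_m$ is locally constant in $m$ when $u$ is locally constant on $P$. A change of variables gives
\begin{equation}
\label{scaling}
\int u\,d\lambda_m=\sum_{j\geq 0,\ \ell^{2j}\mid m}\ell^{-jn}\int_P u(\ell^js)\,d\lambda_{m/\ell^{2j}}(s).
\end{equation}
For an integer $m\geq1$ we set
\begin{equation}
\label{eis}
a(m):=\frac{(2\pi)^{1+n/2}\,m^{n/2}}{\Gamma(1+n/2)\,|L^{\vee}/L|^{1/2}}\prod_{\ell}\delta(L_{\ell},m).
\end{equation}

\begin{definition}
Let $Y$ be Hodge generic, let $\xi\in Y^{\an}$ be of type II with good reduction, and let $m\in\bZ_p$. If $\xi$ is supersingular its {\it mean depth} is
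$$\gamma_m(\xi):=\frac{1}{|\Lambda_p^{\vee}/\Lambda_p|^{1/2}\,\delta(L_p,m)}\int_{\Lambda_p}g_{\xi}\,d\lambda_m .$$
Otherwise we set $\gamma_m(\xi):=0$.
\end{definition}

\subsection{Aim and plan of the paper}
Our aim is to compute the limits of \eqref{measures}. We begin with the orthogonal case.

\begin{theorem}\label{mainorth}
In the orthogonal case let $Y$ be Hodge generic and let $X\subset Y^{\an}$ be an open set of points with good reduction. For $m\in\bZ_p$ the formula
$$\mu_m(\varphi):=c_1(\omega)(\varphi)-\int\gamma_m\,\Delta\varphi$$
defines a positive Radon measure on $X$. It depends continuously on $m$, and it is unchanged when $m$ is multiplied by the square of a unit. For every test function $\varphi$ supported in $X$ and all integers $m\geq 1$,
\begin{equation}
\label{asymorth}
[Z(m)|_Y](\varphi)=a(m)\,\mu_m(\varphi)+O\big(m^{\frac{n-1}{2}+\epsilon}\big).
\end{equation}
In particular, if $m_i\to\infty$ in $\bR$, $m_i\to m$ in $\bZ_p$, and $a(m_i)\gg m_i^{n/2}$, then $a(m_i)^{-1}[Z(m_i)|_Y]$ converges vaguely on $X$ to $\mu_m$.
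\end{theorem}

If $Y$ is projective and has good reduction everywhere one can take $X=Y^{\an}$. For the lattices of polarized K3 surfaces the condition on $a(m_i)$ is automatic; see Example \ref{split}. Theorem \ref{mainorth} says nothing about points of bad reduction.

In the modular case we treat all points, including those near the cusps. Let $Y$ be a smooth connected projective curve over $\bC_p$. Let $j_1,j_2$ be non-constant rational functions on $Y$ that satisfy no modular equation $\Phi_N(j_1,j_2)=0$. (A constant coordinate leads to Hecke orbits, for which see \cite{HMR1,HMR2}.) Let $D_N$ be the pull-back to $Y$ of the closure of the curve $\Phi_N=0$ in ${\mathbb P}^1\times{\mathbb P}^1$. Its degree is $\psi(N)(\deg j_1+\deg j_2)$, where $\psi(N)=N\prod_{\ell\mid N}(1+\ell^{-1})$. The {\it canonical measure} is
$$\mu_{\can}:=j_1^*\delta_{\zeta}+j_2^*\delta_{\zeta},$$
where $\zeta$ is the Gauss point of the $j$-line.

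If $j_1$ and $j_2$ are integral at a point $\xi$ of type II, then the corresponding pair of elliptic curves over $\Omega^{\circ}$ defines $\Lambda$ and $g_{\xi}$ as above. For $0\neq N\in\bZ_p$ and $\xi$ supersingular we set
$$h_N(\xi):=\int_{\Lambda_p}\big(g_{\xi}(s)-g_{\xi}(s/p)\big)\,d\overline{\lambda}_N(s).$$
Here $\overline{\lambda}_N$ is $\lambda_N$ divided by its total mass, and $g_{\xi}(s/p):=0$ if $s\notin p\Lambda_p$. At all other points of type II we set $h_N(\xi):=0$. Finally we put $\rho_0:=\mu_{\can}$ and
$$\rho_N(\varphi):=\mu_{\can}(\varphi)-\frac{12}{(p-1)\,\psi(p^{k})}\int h_N\,\Delta\varphi,\qquad N\neq0,\quad k=v(N).$$

\begin{theorem}\label{mainmod}
For $N\in\bZ_p$ the functional $\rho_N$ is a positive measure on $Y^{\an}$, and it depends continuously on $N$. For every test function $\varphi$ and all integers $N\geq 1$,
\begin{equation}
\label{asymmod}
[D_N](\varphi)=\psi(N)\,\rho_N(\varphi)+O\big(N^{\frac12+\epsilon}\big).
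\end{equation}
In particular, if $N_i\to\infty$ in $\bR$ and $N_i\to N$ in $\bZ_p$, then $\psi(N_i)^{-1}[D_{N_i}]$ converges weakly to $\rho_N$.
\end{theorem}

\begin{theorem}\label{maincrit}
In the situation of Theorem \ref{mainmod} let $N_i\to\infty$. The measures $\psi(N_i)^{-1}[D_{N_i}]$ converge to $\mu_{\can}$ if and only if one of the following holds:

1) $v(N_i)\to\infty$;

2) there is no point of $Y(\bC_p)$ at which both $j_1$ and $j_2$ have supersingular reduction.
\end{theorem}

For smooth curves with irreducible reduction, the ``if" part is Townsend's theorem. The ``only if" part is his expectation. Our last statement describes the limits inside a residue class as averages of divisors.

\begin{theorem}\label{mainlocal}
In either case let $Y\to S_{\bC_p}$ be Hodge generic and let $y\in\cS(\overline{\bF}_p)$. Let $U\subset Y^{\an}$ be the open set of points reducing to $y$, and let $\varphi$ be a test function supported in $U$. Then $c_1(\omega)(\varphi)=0$. If $y$ is not supersingular then $\gamma_m=0$ on $U$. If $y$ is supersingular then every $0\neq s\in\Lambda_p$ deforms, as an endomorphism of the $p$-divisible group, along a formal divisor $Z(s)$, and
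$$-\int\gamma_m\,\Delta\varphi=\frac{1}{|\Lambda_p^{\vee}/\Lambda_p|^{1/2}\,\delta(L_p,m)}\int_{\Lambda_p}[Z(s)|_U](\varphi)\,d\lambda_m(s).$$
\end{theorem}

Section \ref{examples} contains some computations that are needed later, and an explicit example. Section \ref{crys} studies the depth at points of type II and evaluates its sums over lattice vectors. Theorems \ref{mainorth} and \ref{mainlocal} are proved in Section \ref{orth}, and Theorems \ref{mainmod} and \ref{maincrit} in Section \ref{modular}.

\section{Some basic examples}\label{examples}

We write $\sigma(m)$ for the sum of the divisors of $m$.

\begin{example}\label{split}
Let $m\in\bZ_{\ell}$ have $\ell$-adic valuation $k<\infty$. The matrices in $M_2(\bZ_{\ell})$ whose determinant has valuation $k$ form $\sigma(\ell^k)$ cosets of $GL_2(\bZ_{\ell})$, each of volume $\ell^{-2k}(1-\ell^{-1})(1-\ell^{-2})$. Hence
$$\delta(M_2(\bZ_{\ell}),m)=(1-\ell^{-2})\,\sigma(\ell^k)\,\ell^{-k}.$$
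So $a(m)=24\sigma(m)$ in the modular case.

The lattice $M_2(\bZ_{\ell})$ is a sum of two hyperbolic planes. By integrating over an orthogonal complement one gets
\begin{equation}
\label{lower}
\delta(B,m)\geq 1-\ell^{-2},\qquad m\in\bZ_{\ell},
\end{equation}
whenever $B$ has two hyperbolic planes as an orthogonal summand. This applies to every self-dual $B$ of rank at least $5$ with $\ell$ odd. In particular $\delta(L_p,m)\geq 1-p^{-2}$ in both of our cases. It also applies at every $\ell$ to the lattice of K3 surfaces of degree $2d$. For that lattice $n=19$, and $a(m)\gg m^{19/2}$ for all $m$.
\end{example}

\begin{example}\label{quaternion}
Let $\xi$ be supersingular in the modular case. Then $\Lambda_p$ is the maximal order of the quaternion division algebra over $\bQ_p$, with its reduced norm, and $|\Lambda_p^{\vee}/\Lambda_p|=p^2$. The elements whose norm has valuation $k$ form a set of volume $p^{-2k}(1-p^{-2})$, and their norms are uniformly distributed in $p^k\bZ_p^{\times}$. So $\delta(\Lambda_p,m)=(1+p^{-1})p^{-k}$ for $v(m)=k$, and
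\begin{equation}
\label{gammamod}
\gamma_m(\xi)=\frac{1}{(p-1)\,\sigma(p^k)}\int g_{\xi}\,d\overline{\lambda}_m .
\end{equation}
Note that an element of norm $m$ lies in $p\Lambda_p$ if and only if $k\geq2$.
\end{example}

The next computation takes care of the cusps. Let $Y,j_1,j_2$ be as in Theorem \ref{mainmod}. Put $\Psi_m=\prod_{d^2\mid m}\Phi_{m/d^2}$. This polynomial has integer coefficients, and up to sign it is monic of degree $\sigma(m)$ in each variable. With $v^-(j)=\max(0,-v(j))$ we set
\begin{equation}
\label{Fm}
F_m:=v(\Psi_m(j_1,j_2))+\sigma(m)\big(v^-(j_1)+v^-(j_2)\big).
\end{equation}
This function is finite at points of type II, because $\Psi_m(j_1,j_2)$ is a non-zero rational function.

\begin{proposition}\label{cusps}
Let $\xi$ be a point of type II at which $j_1$ or $j_2$ is not integral. Then $F_m(\xi)=O(m^{1/2+\epsilon})$.
\end{proposition}

{\it Proof}. If exactly one of $j_1,j_2$ is integral then $F_m(\xi)=0$, since $\Psi_m$ is monic in the other variable. Otherwise write $j_i(\xi)=J(q_i)$ with Tate parameters $q_i\in\Omega$, so that $v(q_i)=v^-(j_i)>0$. The roots of $\Psi_m(J(q_1),\cdot)$ are the numbers $J(q')$ with $q'^{\,d}=q_1^a$ and $ad=m$. Since $J(q)\in q^{-1}+\bZ[[q]]$ we have
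$$v(J(q_2)-J(q'))=v(q_2-q')-v(q_2)-v(q').$$
Summing over the roots gives
$$F_m(\xi)=\sum_{ad=m}v(q_2^d-q_1^a).$$
There are $O(m^{\epsilon})$ terms. A term with $a\,v(q_1)\neq d\,v(q_2)$ equals the smaller of these two numbers, which is at most $(m\,v(q_1)v(q_2))^{1/2}$.

At most one term remains. For it $(a,d)=(ca_0,cd_0)$, where $a_0/d_0$ is the fraction $v(q_2)/v(q_1)$ in lowest terms. This term equals $(m\,v(q_1)v(q_2))^{1/2}+v(1-u^c)$, where $u=q_1^{a_0}q_2^{-d_0}$ is a unit independent of $m$. The unit $u$ is not a root of unity, for otherwise some $F_m(\xi)$ would be infinite. Suppose $v(1-u^c)>1/(p-1)$. Then the residue of $u$ has a finite order $c_0$ dividing $c$, and
$$v(1-u^c)=v(\log u^c)=v(c/c_0)+v(\log u^{c_0}).$$
Since $\log u^{c_0}\neq0$, this is $O(\log 2m)$. \qed

\begin{example}
We illustrate the theorems on a line; this example is not used later. Let $p\geq13$. Let $\alpha,\beta\in W(\bF_{p^2})$ lift supersingular invariants different from $0$ and $1728$, and let $c$ be a unit of $\bC_p$ whose residue is not in $\bF_{p^2}$. Consider the line
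$$j_2-\beta=c\,(j_1-\alpha).$$
The functions $j_1-\alpha$ and $j_2-\beta$ are coordinates on the deformation spaces of the two supersingular curves. An element $s\in\Lambda_p$ of unit norm is an isomorphism of $p$-divisible groups, defined over $\bF_{p^2}$ for suitable models of the curves. So $Z(s)$ is a graph $j_2-\beta=\theta_s(j_1-\alpha)$, where $\theta_s$ has coefficients in $W(\bF_{p^2})$ and $v(\theta_s(0))\geq 1$. As $c-\theta_s'(0)$ is a unit, the graph meets the line in exactly one point of the residue class, and at that point $v(j_1-\alpha)\geq1$. For $p\nmid N$, Theorem \ref{mainlocal} and \eqref{gammamod} show that $\rho_N$ gives this class the mass $12/(p-1)$, out of a total mass $2$. So, as $N\to\infty$ through integers prime to $p$, the proportion of points of $D_N$ with $v(j_1-\alpha)>1/2$ tends to $6/(p-1)$.
\end{example}

\section{Crystalline view on the depth}\label{crys}

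In this section we treat the two cases together.

\subsection{The rescaled obstruction}
We use the Grothendieck--Messing theorem \cite[Ch.~V]{Me} in the following form. Let $p$ be nilpotent in a ring $C$, let $I\subset C$ be an ideal with nilpotent divided powers, and consider an abelian scheme over $C$. An endomorphism of its reduction modulo $I$ has a crystalline realization on $H^1_{\dR}$ over $C$, which depends additively on the endomorphism. The endomorphism lifts to $C$ if and only if this realization preserves $\Fil$.

Fix $x\in\cS(\Omega^{\circ})$ and write $g=g_x$. By (S1) a lift of a special endomorphism is special. So (S4) gives
\begin{equation}
\label{equation}
g(s)=v(f_s(x))>0\qquad\text{for}\quad 0\neq s\in\Lambda,
\end{equation}
and the subgroup $\Lambda^{r}=\{s\in\Lambda;\ g(s)\geq r\}$ consists exactly of those $s$ that lift modulo $I_r$. The following lemma is a form of Drinfeld's rigidity lemma \cite[\S1]{Ka}.

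\begin{lemma}\label{rigid}
For $s\in\Lambda$ we have $g(ps)\geq\min(p\,g(s),\,g(s)+1)$. Consequently each $\Lambda^r$ has $p$-power index in $\Lambda$. If $e\geq1$ is such that $g\geq 1/e$ on a basis of $\Lambda$, then $p^{\nu}\Lambda\subset\Lambda^2$ for
$$\nu=\left\lceil\frac{\log e}{\log p}\right\rceil+1 .$$
\end{lemma}

{\it Proof}. Let $s\in\Lambda^r$ and put $r'=\min(pr,r+1)$. The ideal $I_r/I_{r'}$ has zero $p$-th power, so it has nilpotent divided powers. It is also killed by $p$. The realization of $s$ over $\Omega^{\circ}/I_{r'}$ preserves $\Fil$ modulo $I_r$. Hence the realization of $ps$ preserves $\Fil$, and $ps\in\Lambda^{r'}$. Starting from $r=1/e$, the operation $r\mapsto r'$ produces a number $\geq 1$ after $\nu-1$ steps, and it adds $1$ at each later step. \qed

\medskip

We extend $g$ to $\Lambda_p$ by setting $g(s)=\sup\{r;\ s\in\Lambda^r\otimes\bZ_p\}$. The subgroups $\Lambda^r\otimes\bZ_p$ are open in $\Lambda_p$, and they meet $\Lambda$ in $\Lambda^r$. So this is indeed an extension. It is positive, it is invariant under $\bZ_p^{\times}$, and it is locally constant wherever it is finite.

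The ideal $I_2$ is stable under the divided powers $a^i/i!$, and these are nilpotent modulo every $I_r$. So each $s\in\Lambda^2$ has a realization on $H_x=H^1_{\dR}(A_x/\Omega^{\circ})$. Let $\ob_x(s)\in\Hom(\Fil,H_x/\Fil)$ be the induced map. We extend $\ob_x$ by $\bZ_p$-linearity to $\Lambda^2\otimes\bZ_p$, and then to $\Lambda_p$ by the formula
\begin{equation}
\label{rescale}
\ob_x(s):=p^{-\nu}\ob_x(p^{\nu}s)\in\Hom(\Fil,H_x/\Fil)[1/p].
\end{equation}
This does not depend on the choice of a large $\nu$. The same rescaling, with a polar order logarithmic in the ramification, is used in \cite{BM} to evaluate $\delta$-modular forms at ramified points.

By Grothendieck--Messing, applied to $\Omega^{\circ}/I_r$ for all $r\geq2$, we have
\begin{equation}
\label{depthob}
g(s)=v(\ob_x(s))\qquad\text{for}\quad s\in\Lambda^2\otimes\bZ_p .
\end{equation}
Indeed, for each $r\geq 2$ the conditions $g\geq r$ and $v(\ob_x)\geq r$ define open subgroups of $\Lambda^2\otimes\bZ_p$ with the same intersection with $\Lambda^2$. In particular, $g$ is finite on $\Lambda_p\setminus\{0\}$ if and only if $\ob_x$ is injective on $\Lambda_p$.

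\subsection{Points of type II}
From now on $Y$ is Hodge generic.

\begin{lemma}\label{wronski}
Let $w$ be a non-zero rational section of $\omega|_Y$ and let $\partial$ be a non-zero rational vector field on $Y$. Then $w,\nabla_{\partial}w,\dots,\nabla_{\partial}^{n+1}w$ form a basis of $V_{\dR}$ at the generic point of $Y$.
\end{lemma}

{\it Proof}. We work over $\bC$. By \cite[Thm.~1]{An} the connected algebraic monodromy group of the local system underlying $V_{\dR}|_Y$ is normal in the derived generic Mumford--Tate group, which here is the full special orthogonal group. For $n\geq3$ that group is almost simple, and the monodromy is infinite because the period map is not constant. For $n=2$ it has two simple factors, and the monodromy is infinite in each because both coordinates are non-constant. So in both cases the monodromy representation is irreducible.

If the lemma failed, the coordinates of $w$ in a local horizontal basis would have zero Wronskian. The horizontal sections orthogonal to $\omega$ would then form a non-zero proper subspace. By analytic continuation this subspace is invariant under monodromy, which is a contradiction. \qed

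\begin{proposition}\label{generic}
Let $\xi\in Y^{\an}$ be a point of type II with good reduction. Then $g_{\xi}$ is finite and locally constant on $\Lambda_p\setminus\{0\}$, and on that set $g_{\xi}(ps)>g_{\xi}(s)$. There is an integer $\nu$ such that
\begin{equation}
\label{linear}
g_{\xi}(ps)=g_{\xi}(s)+1\qquad\text{for}\quad 0\neq s\in p^{\nu}\Lambda_p .
\end{equation}
\end{proposition}

{\it Proof}. It is enough to prove finiteness. Local constancy then holds, the inequality follows from Lemma \ref{rigid} by density of $\Lambda$, and \eqref{linear} follows from \eqref{depthob}.

We first replace $\xi$ by the Gauss point of a disc. Let $x\in Y(\Omega)$ be a point over $\xi$. Choose a rational function $z$ on $Y$ such that $z(x)$ is a unit whose residue is transcendental over $\overline{\bF}_p$. Every point of the disc $v(z-z(x))>0$ in ${\mathbb P}^1_{\Omega}$ then lies over the Gauss point of ${\mathbb P}^1_{\bC_p}$. Since $x$ lies over the generic point of $Y$, the map $z$ is \'etale at $x$. So it identifies a small neighborhood $D$ of $x$ in $Y_{\Omega}^{\an}$ with a closed subdisc of that disc. The image of $D$ in $Y^{\an}$ is connected and lies in a fiber of $z$, which is finite. Hence this image is $\{\xi\}$.

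Let $t$ be a coordinate on $D$, affine in $z$ and vanishing at $x$, and put $R=\Omega^{\circ}\langle t\rangle$. Choose an affine open subset of $\cS$ containing the reduction of $x$, and finitely many generators of its ring. After shrinking $D$, each generator is congruent modulo $I_2R$ to its value at $x$. So $D\to S$ comes from a point of $\cS(R)$ that is congruent to $x$ modulo $I_2R$. The Gauss point of $D$ gives an injection $R\to\Omega'^{\circ}$ for some $\Omega'$, and hence a point $x'\in\cS(\Omega'^{\circ})$ that again lies over $\xi$. We may use $x'$ to compute $g_{\xi}$. Since $x'\equiv x$ modulo $I_2$, the two points have the same groups $\Lambda$ and $\Lambda^2$. It remains to show that $\ob_{x'}$ is injective on $\Lambda^2\otimes\bZ_p$.

Modulo $I_2R$ the abelian scheme $A_R$ is constant. So every $s\in\Lambda^2$ defines an endomorphism of $A_R$ modulo $I_2R$, whose realization is a horizontal section $s_R$ of $V_{\dR}\otimes R$. We extend $s\mapsto s_R$ by $\bZ_p$-linearity. The resulting map preserves the quadratic forms, and $Q$ is non-degenerate on $\Lambda\otimes\bQ_p$. So this map is injective on $\Lambda^2\otimes\bZ_p$.

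Suppose that $\ob_{x'}(s)=0$. Since $R\to\Omega'^{\circ}$ is injective, $s_R$ preserves $\Fil$ over $R$. By (S3) it is orthogonal to $w$. Being horizontal, it is orthogonal to $\nabla^i_{\partial}w$ for all $i$, where $\partial=d/dz$. These vectors span $V_{\dR}$ on $D$ by Lemma \ref{wronski}, because $D$ lies over the generic point of $Y$. Therefore $s_R=0$, and so $s=0$. \qed

\subsection{Summing the depth}
We recall two facts from the theory of modular forms. First, the $m$-th coefficient of a cusp form of weight $1+n/2$ on a congruence subgroup is
\begin{equation}
\label{cuspbound}
O\big(m^{\frac{n-1}{2}+\epsilon}\big).
\end{equation}
For $n=2$ this is the Ramanujan bound \cite{De}. For $n\geq3$ it follows from the bound $O(m^{(n+1)/4+\epsilon})$ given by Kloosterman sums \cite{Iw}.

Second, let $\Lambda$ be a positive definite quadratic lattice of rank $n+2\geq4$ and let $u$ be a locally constant function on $\Lambda_p$. Then
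\begin{multline}
\label{siegel}
\sum_{s\in\Lambda,\ Q(s)=m}u(s)=\frac{(2\pi)^{1+n/2}\,m^{n/2}}{\Gamma(1+n/2)\,|\Lambda^{\vee}/\Lambda|^{1/2}}\prod_{\ell\neq p}\delta(\Lambda\otimes\bZ_{\ell},m)\int_{\Lambda_p} u\,d\lambda_m\\
+O\big(m^{\frac{n-1}{2}+\epsilon}\big).
\end{multline}
Indeed, we may take for $u$ the characteristic function of a coset of some $p^t\Lambda_p$. The left side is then a coefficient of the theta series of a lattice coset. Siegel's formula for cosets \cite{Sh} gives its Eisenstein part, and \eqref{cuspbound} bounds the rest.

By (S4) and \eqref{equation}, the valuation at $\xi$ of a local equation of $Z(m)$ is
\begin{equation}
\label{green}
G_m(\xi):=\sum_{s\in\Lambda,\ Q(s)=m}g_{\xi}(s).
\end{equation}

\begin{proposition}\label{count}
Let $\xi\in Y^{\an}$ be a point of type II with good reduction. The function $m\mapsto\gamma_m(\xi)$ is finite and continuous on $\bZ_p$, and it is invariant under multiplication of $m$ by squares of units. For integers $m\geq1$,
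$$G_m(\xi)=a(m)\,\gamma_m(\xi)+O\big(m^{\frac{n-1}{2}+\epsilon}\big).$$
\end{proposition}

{\it Proof}. Let $P=\Lambda_p\setminus p\Lambda_p$. For $j\geq0$ let $u_j$ be the function equal to $g_{\xi}(p^js)$ on $P$ and to $0$ on $p\Lambda_p$. By Proposition \ref{generic} the $u_j$ are locally constant, and
\begin{equation}
\label{uj}
u_j=u_{\nu}+(j-\nu){\bf 1}_P\qquad\text{for}\quad j\geq\nu .
\end{equation}
In particular $u_j=O(1+j)$ uniformly on $\Lambda_p$.

Assume first that $\xi$ is not supersingular. Then $\Lambda$ has rank at most $n+1$, so the sum \eqref{green} has $O(m^{(n-1)/2+\epsilon})$ terms. A term with $s\in p^jP$ has $p^{2j}\leq m$, so it is $O(\log 2m)$. Since $\gamma_m(\xi)=0$, this proves the proposition in this case.

Assume now that $\xi$ is supersingular. By (S2) we have $\Lambda\otimes\bZ_{\ell}\simeq L_{\ell}$ for all $\ell\neq p$. Since $L_p$ is self-dual it follows that
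$$|\Lambda^{\vee}/\Lambda|=|L^{\vee}/L|\cdot|\Lambda_p^{\vee}/\Lambda_p| .$$
Write $m_j=m/p^{2j}$. Then
$$G_m(\xi)=\sum_{p^{2j}\mid m}\ \sum_{s\in\Lambda,\ Q(s)=m_j}u_j(s).$$
We apply \eqref{siegel} to each inner sum. By \eqref{uj} only finitely many functions are involved, so the $j$-th error is $O((1+j)\,m_j^{(n-1)/2+\epsilon})$. The sum of these errors is $O(m^{(n-1)/2+\epsilon})$. For $\ell\neq p$ we have $\delta(L_{\ell},m_j)=\delta(L_{\ell},m)$. So, by \eqref{eis}, the main terms add up to
$$\frac{a(m)}{|\Lambda_p^{\vee}/\Lambda_p|^{1/2}\,\delta(L_p,m)}\sum_{p^{2j}\mid m}p^{-jn}\int u_j\,d\lambda_{m_j}.$$
By \eqref{scaling} this equals $a(m)\gamma_m(\xi)$.

The $j$-th term of the last sum, taken to be zero when $p^{2j}\nmid m$, is a locally constant function of $m\in\bZ_p$. It is $O((1+j)p^{-jn})$ uniformly in $m$. So $\int g_{\xi}\,d\lambda_m$ is finite and continuous in $m$. The same argument shows that $\delta(L_p,m)$ is continuous, and it is bounded below by Example \ref{split}. The invariance follows from the substitution $s\mapsto cs$ with $c\in\bZ_p^{\times}$. \qed

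\section{Applications to orthogonal Shimura varieties}\label{orth}

\subsection{Limit measures}
We use the modularity theorem of Borcherds \cite{Bo}, in the form given in \cite[Thm.~B]{HM}. Let $\chi:\Pic(S)\to\bR$ be a homomorphism. Then there is a holomorphic modular form of weight $1+n/2$, with values in the Weil representation $\bC[L^{\vee}/L]$, whose constant term is $-\chi(\omega){\mathfrak e}_0$ and whose $m$-th coefficient along ${\mathfrak e}_0$ is $\chi(Z(m))$.

The Eisenstein series with constant term ${\mathfrak e}_0$ has $m$-th coefficient $-a(m)$ along ${\mathfrak e}_0$ \cite{BK}. Adding $\chi(\omega)$ times this series to the form above gives a cusp form. So \eqref{cuspbound} yields
\begin{equation}
\label{borcherds}
\chi(Z(m))=a(m)\,\chi(\omega)+O\big(m^{\frac{n-1}{2}+\epsilon}\big).
\end{equation}

\medskip

{\it Proof of Theorem \ref{mainorth}}. Fix a test function $\varphi$ supported in $X$. We claim that the homomorphism $\cL\mapsto c_1(\cL)(\varphi)$ factors through the surjection $\Pic(\cS)\to\Pic(S)$. Let $\cL$ have a section $\tau$ that trivializes it on $S$. The special fiber of $\cS$ is smooth, so its irreducible components $\cS_i$ are disjoint and reduced, and $\dv\tau=\sum n_i\cS_i$. The points of $X$ that reduce into $\cS_i$ form an open set $X_i$, on which $v(\tau)=n_i$. The sets $X_i$ partition $X$. So $\varphi$ is a sum of test functions supported in them, and the Laplacian of each of these has total mass $0$. Hence \eqref{c1} vanishes, as claimed.

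By Proposition \ref{generic} the numbers $G_m(\xi)$ are finite, so $Y$ does not map into $Z(m)$. Formula \eqref{c1}, applied to the canonical section of ${\mathcal O}(Z(m))$, reads
$$[Z(m)|_Y](\varphi)=c_1({\mathcal O}(Z(m)))(\varphi)-\int G_m\,\Delta\varphi .$$
The first term on the right is evaluated by \eqref{borcherds}. The measure $\Delta\varphi$ is supported on finitely many points of type II in $X$, so the second term is evaluated by Proposition \ref{count}. This proves \eqref{asymorth}. The same proposition shows that $\mu_m(\varphi)$ is continuous in $m\in\bZ_p$ and invariant under squares of units.

It remains to check positivity. Let $m\in\bZ_p$ and choose a non-zero value $b$ of $Q$ on $L$. For each prime $\ell$ dividing $2|L^{\vee}/L|$, the density $\delta(L_{\ell},\cdot)$ is constant and positive near $b$. These primes are different from $p$. So there are integers $m_i\to\infty$ that tend to $m$ in $\bZ_p$ and are close to $b$ at all of these primes. At the other primes \eqref{lower} applies, and therefore $a(m_i)\gg m_i^{n/2}$. For $\varphi\geq0$ we get
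$$\mu_m(\varphi)=\lim\mu_{m_i}(\varphi)=\lim a(m_i)^{-1}[Z(m_i)|_Y](\varphi)\geq0 .$$
The remaining assertions follow from fact 2) of Section \ref{basic}. \qed

\medskip

The next corollary shows that condition 1) of Theorem \ref{maincrit} has no analogue for $n\geq3$.

\begin{corollary}
In the orthogonal case let $Y$ be projective and Hodge generic, with good reduction everywhere.

1) If $Y^{\an}$ has no supersingular point then $\mu_m=c_1(\omega)$ for all $m$.

2) If $Y^{\an}$ has both supersingular and non-supersingular points of type II then $\mu_0\neq c_1(\omega)$.
\end{corollary}

{\it Proof}. Assertion 1 is clear. At a supersingular point $\xi$ the space $\Lambda\otimes\bQ_p$ has dimension at least $5$, so it is isotropic and $\lambda_0\neq0$. Since $g_{\xi}>0$ we get $\gamma_0(\xi)>0$. At a non-supersingular point $\xi'$ we have $\gamma_0(\xi')=0$. A test function with $\Delta\varphi=\delta_{\xi}-\delta_{\xi'}$ then distinguishes the two measures. \qed

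\subsection{Residue classes}
{\it Proof of Theorem \ref{mainlocal}}. A generator $\tau$ of $\omega$ near $y$ has no zeros or poles on $U$ and satisfies $v(\tau)=0$ there. So $c_1(\omega)(\varphi)=0$. Every point of $U$ has $\Lambda=V(y)$, which settles the non-supersingular case.

Let $y$ be supersingular and let $0\neq s\in\Lambda_p$. Let $(T,{\mathfrak m})$ be the completed local ring at $y$ of $\cS\otimes W(\overline{\bF}_p)$. The locus $Z(s)$ over which $s$ deforms is defined by an ideal $J\subset T$ \cite[Prop.~2.9]{RZ}. For each $i$, Drinfeld's rigidity lemma shows that all elements of $p^k\Lambda_p$ deform to $T/{\mathfrak m}^i$ if $k$ is large. Together with the Serre--Tate theorem \cite{Ka} this gives
\begin{equation}
\label{approx}
J+{\mathfrak m}^i=(f_{s'})+{\mathfrak m}^i
\end{equation}
for all $s'\in\Lambda$ close enough to $s$. By the Artin--Rees lemma $J\cap{\mathfrak m}^i\subset{\mathfrak m}J$ for large $i$. So $J/{\mathfrak m}J$ is cyclic, and $J$ is generated by one element $f_s$.

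Let $x$ be a point over some $\xi\in U$. For any $r$, the map $T\to\Omega^{\circ}/I_r$ kills a power of ${\mathfrak m}$. So \eqref{approx} and \eqref{equation} give $v(f_s(x))=g_{\xi}(s)$. By Proposition \ref{generic} the analytic function $f_s$ is not zero on any component of $U$. Hence, by \eqref{PL},
$$[Z(s)|_U](\varphi)=-\int g_{\xi}(s)\,\Delta\varphi(\xi).$$
The right side is a finite linear combination of $\lambda_m$-integrable functions of $s$. Integrating it against $\lambda_m$ gives the theorem. \qed

\section{Applications to modular correspondences}\label{modular}

Let $Y,j_1,j_2$ be as in Theorem \ref{mainmod}, and recall the function $F_m$ from \eqref{Fm}. We set $\gamma_m=0$ at the points of type II where $j_1$ or $j_2$ is not integral.

\subsection{Isogenies of given degree}

\begin{proposition}\label{alltypeII}
For every point $\xi\in Y^{\an}$ of type II,
$$F_m(\xi)=12\,\sigma(m)\,\gamma_m(\xi)+O\big(m^{\frac12+\epsilon}\big).$$
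\end{proposition}

{\it Proof}. By Proposition \ref{cusps} we may assume that $j_1$ and $j_2$ are integral at $\xi$. Remove the poles of $j_1$ and $j_2$ from $Y$ and pass to a connected finite cover that carries level $M$ structures. This gives a Hodge generic curve in $S$. Any point of it above $\xi$ is of type II, has good reduction, and has the same pair $(\Lambda,g_{\xi})$.

On $\cS$ we have the equality of divisors
$$Z(m)=2\,\dv\Psi_m(j_1,j_2).$$
To check this over $\bC$, pull both sides back to the square of the upper half plane. Then $Z(m)$ is the sum of the graphs of all integral matrices of determinant $m$, while $\dv\Psi_m$ is the same sum over matrices taken up to sign. Neither side has a vertical component, since $\Psi_m$ is monic and the generic pair of elliptic curves in characteristic $p$ is not isogenous. It follows that $G_m(\xi)=2F_m(\xi)$. We conclude by Proposition \ref{count} and the formula $a(m)=24\sigma(m)$. \qed

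\medskip

Let $T_m=\sum_{d^2\mid m}D_{m/d^2}$. This is the divisor of $\Psi_m(j_1,j_2)$ plus $\sigma(m)$ times the polar divisors of $j_1$ and $j_2$. On the $j$-line the function $v^-(j)$ has Laplacian $\delta_{\zeta}-\delta_{\infty}$. Therefore
$$j_i^*\delta_{\zeta}(\varphi)=[j_i^*\infty](\varphi)+\int v^-(j_i)\,\Delta\varphi .$$
Combining this with \eqref{PL} we get
\begin{equation}
\label{Tm}
[T_m](\varphi)=\sigma(m)\,\mu_{\can}(\varphi)-\int F_m\,\Delta\varphi .
\end{equation}

\subsection{Cyclic isogenies}
{\it Proof of Theorem \ref{mainmod}}. Let $\mob$ denote the M\"obius function. We have
$$D_N=\sum_{d^2\mid N}\mob(d)\,T_{N/d^2},\qquad \psi(N)=\sum_{d^2\mid N}\mob(d)\,\sigma(N/d^2).$$
By \eqref{Tm}, the estimate \eqref{asymmod} will follow if we show that, for every $\xi$ of type II,
\begin{equation}
\label{goal}
\sum_{d^2\mid N}\mob(d)\,F_{N/d^2}(\xi)=\frac{12\,\psi(N')}{p-1}\,h_N(\xi)+O\big(N^{\frac12+\epsilon}\big).
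\end{equation}
Here $N=p^kN'$ with $p\nmid N'$, so that $\psi(N)=\psi(p^k)\psi(N')$.

We insert Proposition \ref{alltypeII} into the left side. The errors add up to $O(N^{1/2+\epsilon})$. If $\xi$ is not supersingular there is no main term, and $h_N(\xi)=0$. Let $\xi$ be supersingular. By \eqref{gammamod} the main term of $F_m(\xi)$ is
$$\frac{12\,\sigma(m')}{p-1}\int g_{\xi}\,d\overline{\lambda}_m,$$
where $m'$ is the part of $m$ prime to $p$. The integral does not change when $m$ is divided by the square of a $p$-adic unit. So the integers $d$ prime to $p$ contribute
$$\frac{12\,\psi(N')}{p-1}\int g_{\xi}\,d\overline{\lambda}_N .$$
Squarefree integers $d$ divisible by $p$ occur only if $k\geq2$, and then they contribute
$$-\frac{12\,\psi(N')}{p-1}\int g_{\xi}\,d\overline{\lambda}_{N/p^2}.$$
By Example \ref{quaternion}, if $k\geq 2$ the map $s\mapsto s/p$ carries $\overline{\lambda}_N$ to $\overline{\lambda}_{N/p^2}$, while if $k\leq1$ no vector of norm $N$ is divisible by $p$. This proves \eqref{goal}.

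On $\bZ_p\setminus\{0\}$ the function $N\mapsto h_N(\xi)$ is continuous, by Proposition \ref{count} and \eqref{gammamod}. It is also bounded, since by \eqref{linear} the integrand $g_{\xi}(s)-g_{\xi}(s/p)$ is bounded. As $\psi(p^k)\to\infty$, it follows that $\rho_N(\varphi)$ is continuous on all of $\bZ_p$. Finally, every $N\in\bZ_p$ is a limit of integers $N_i\to\infty$, and $\psi(N_i)\geq N_i$. So
$$\rho_N(\varphi)=\lim\psi(N_i)^{-1}[D_{N_i}](\varphi).$$
This gives the positivity of $\rho_N$ and the weak convergence. \qed

\medskip

{\it Proof of Theorem \ref{maincrit}}. Let $U\subset Y^{\an}$ be the set of points at which both coordinates have supersingular reduction. It is open. So, if it is not empty, it contains both $\bC_p$-points and points of type II.

If 2) holds then $U$ is empty, and $\rho_N=\mu_{\can}$ for all $N$. If 1) holds then $N_i\to0$ in $\bZ_p$, and $\rho_0=\mu_{\can}$. In both cases Theorem \ref{mainmod} gives convergence to $\mu_{\can}$.

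Suppose that neither condition holds. Then a subsequence of $(N_i)$ converges in $\bZ_p$ to some $N\neq0$, and along this subsequence the measures tend to $\rho_N$. Choose a point $\xi\in U$ of type II, and a point $\xi'$ of type II at which $j_1$ is not integral. The integrand defining $h_N(\xi)$ is everywhere positive by Proposition \ref{generic}. Hence $h_N(\xi)>0$, while $h_N(\xi')=0$. For a test function with $\Delta\varphi=\delta_{\xi}-\delta_{\xi'}$ we get $\rho_N(\varphi)<\mu_{\can}(\varphi)$. So the measures do not converge to $\mu_{\can}$. \qed

\end{document}
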